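\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill\rule{2mm}{3mm}\vspace{3mm}}
\def\EE{\mathbb E}\def\PP{\mathbb P}\def\QQ{\mathbb Q}\def\RR{\mathbb R}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cM{\mathcal M}
\def\cX{\mathcal X}\def\cZ{\mathcal Z}
\def\ep{\epsilon}\def\la{\lambda}
\def\Var{{\rm Var}\,}\def\Cov{{\rm Cov}}

\begin{document}
\title{\large\bf Superprocesses in a white noise environment:\\
existence in the plane and critical lifetime on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Mytnik's superprocess in an environment that is white in both time and
space. In the plane, we prove that the regularized process converges when the
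noise lies in the critical window and the mass is divided by a logarithm. The limit
is a continuous Markov process that dies out in finite time, and its law is given
explicitly in terms of the critical stochastic heat flow. On the line, we prove that
the critical process survives until time $t$ with probability $O(t^{-1-\kappa})$ for
some $\kappa>0$. In particular, its expected lifetime is finite.
\end{abstract}

\section{Introduction}
\subsection{Superprocesses in random environments}
Mytnik \cite{M} obtained superprocesses in random environments as limits of branching
Brownian particles whose offspring laws are perturbed by a common random field.
Such a process $X$ takes values in the space $\cM_F$ of finite measures on $\RR^d$.
Given a drift $\nu\in\RR$ and a bounded covariance function $g$, it is characterized
by the requirement that, for $\phi\in C_b^2$,
\begin{equation}\label{MP1}
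M_t^\phi=X_t(\phi)-X_0(\phi)-\int_0^tX_s(\tfrac12\Delta\phi+\nu\phi)\,ds
\end{equation}
be a continuous martingale with
\begin{equation}\label{MP2}
\langle M^\phi\rangle_t=2\int_0^tX_s(\phi^2)\,ds
+\int_0^t\!\!\iint g(x-y)\phi(x)\phi(y)X_s(dx)X_s(dy)\,ds .
\end{equation}
Mytnik, Xiong and Zeitouni \cite{MXZ} represented $X$ by a Brownian snake, whose
lifetime process is a reflected Brox diffusion when the environment is constant in
space. Persistence and local extinction are studied in \cite{MX,CRZ,HXX}.

We consider the opposite extreme $g=\delta_0$, in which different locations see
independent environments. For $d=1$ the process has a density, which solves
\begin{equation}\label{SPDE}
\partial_tX=\tfrac12X''+\nu X+\sqrt{2X+X^2}\,\dot W
\end{equation}
with a space-time white noise $\dot W$. Nakashima \cite{N15} derived this equation,
for $\nu=0$, from branching random walks. For $d=2$ the last term of \eqref{MP2} has
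no meaning. Perkowski and Rosati \cite{PR} constructed a planar superprocess in a
white noise that does not depend on time, but their renormalization relies on
subcritical scaling, which fails for space-time noise.

This leaves two basic questions. Is there a nontrivial process in the plane? And on
the line, where the process exists, how long does a critical population live?

\subsection{The critical stochastic heat flow}
Let $d=2$. Fix $\varrho\in\RR$ and an even probability density $j\in C_c^\infty$.
Put $J=j*j$, $J_\ep=\ep^{-2}J(\cdot/\ep)$, and
\[
g_\ep=\beta_\ep J_\ep,\qquad
\beta_\ep=\frac{2\pi}{\log(1/\ep)}+\frac{\varrho}{\log^2(1/\ep)} .
\]
Let $\dot W^\ep$ be Gaussian, white in time, with spatial covariance $g_\ep$, and let
$Z^\ep_{s,t}(x,y)$ be the fundamental solution of
\begin{equation}\label{SHE}
\partial_tu=\tfrac12\Delta u+u\dot W^\ep .
\end{equation}
Write $Z^\ep_{s,t}(\phi,f)=\iint\phi(x)Z^\ep_{s,t}(x,y)f(y)\,dx\,dy$, and let $p_t$ and
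$P_t$ be the Brownian kernel and semigroup. The limit of $Z^\ep$ is the critical
stochastic heat flow of Caravenna, Sun and Zygouras \cite{CSZ23}. We use the
following known facts.

\begin{itemize}
\item[(S1)] As $\ep\to0$, $(Z^\ep_{s,t})_{s\le t}$ converges in law, as a continuous
process of Radon measures on $\RR^4$ with the vague topology, to a process
$\cZ=\cZ^\vartheta$ with the same mean. The parameter $\vartheta\in\RR$ is determined by
$\varrho$ and $j$ \cite{Ts}.
\item[(S2)] Let $0\le\phi\in C_c$. The variance of $Z^\ep_{0,t}(1,\phi)$ stays bounded as
$\ep\to0$ \cite{BC,CSZ19}. The positive integer moments of $\cZ^\vartheta_{0,t}(1,\phi)$
are finite and nondecreasing in $\vartheta$ \cite{GQT,CSZ23}.
\item[(S3)] With $\phi^t=\phi(\cdot/\sqrt t)$, the variable
$\cZ^\vartheta_{0,t}(\phi^t,f^t)$ has the law of $t\,\cZ^{\vartheta+\log t}_{0,1}(\phi,f)$.
The covariance density of $\cZ^\vartheta_{0,1}$ is a positive constant times
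\[
p_{1/2}\Big(\frac{y+y'-x-x'}2\Big)\iint_{0<a<b<1}
p_{2a}(x-x')\,G_\vartheta(b-a)\,p_{2(1-b)}(y-y')\,da\,db ,
\]
where $G_\vartheta(s)=\int_0^\infty e^{\vartheta u}s^{u-1}\Gamma(u)^{-1}du$
\cite{CSZ23,Ts}.
\end{itemize}

Given $0\le t_1<\dots<t_m=T$ and nonnegative $f_1,\dots,f_m\in C_c^\infty$, set
\begin{equation}\label{defM}
M_r=\sum_{i:\,t_i\ge T-r}\Big(\cZ_{T-r,t_i}(1,f_i)-\int f_i\Big),\qquad0\le r\le T.
\end{equation}
We will see that $M$ is a continuous martingale. The quadratic variation of
martingales of this kind is described in \cite{N25}, but we will not need its form.

\subsection{Main results}
Our first theorem constructs the process in the plane. We identify a density with
the measure that it defines.

\begin{thm}\label{thm1}
Let $d=2$, and let $X^\ep$ solve \eqref{MP1}--\eqref{MP2} with $\nu=0$, $g=g_\ep$ and
$X^\ep_0=\beta_\ep^{-1}\mu$, where $0\le\mu\in C_c(\RR^2)$.
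\begin{itemize}
\item[{\bf(a)}] As $\ep\to0$, $\beta_\ep X^\ep$ converges in law in $C_{\cM_F}[0,\infty)$.
The law of the limit $\cX$ depends only on $\mu$ and $\vartheta$, and is given by
\begin{equation}\label{formula}
\EE\exp\Big(-\sum_i\cX_{t_i}(f_i)\Big)
=\EE\exp\Big(-\sum_i\cZ_{0,t_i}(\mu,f_i)-M_T-\tfrac12\langle M\rangle_T\Big).
\end{equation}
\item[{\bf(b)}] $\cX$ is a time-homogeneous Markov process.
\item[{\bf(c)}] $\cX$ dies out in finite time. More precisely, for all $t>0$,
\[
\PP(\cX_t\ne0)\le C_\vartheta\,\mu(1)\,t^{-1}\log(2+1/t).
\]
\item[{\bf(d)}] If instead the initial measures are nonzero and satisfy
$\beta_\ep X^\ep_0(1)\to0$, then $X^\ep_t(1)/X^\ep_0(1)\to0$ in probability for every $t>0$.
\end{itemize}
\end{thm}

\begin{rem}\rm
Differentiating \eqref{formula} gives $\EE\cX_t(f)=\mu(P_tf)$ and
\[
\Var\cX_t(f)=\Var\cZ_{0,t}(\mu,f)+2\,\Cov\big(\cZ_{0,t}(\mu,f),\cZ_{0,t}(1,f)\big).
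\]
For nonzero $\mu$ and $f$ both terms are positive. The first is quadratic in $\mu$ and
comes from the environment. The second is linear in $\mu$ and comes from branching,
even though the branching rate $2\beta_\ep$ of $\beta_\ep X^\ep$ tends to zero. Thus $\cX$
is neither a super-Brownian motion nor a stochastic heat flow. Part (d) shows that
the logarithmic amount of mass is necessary.
\end{rem}

We now turn to the line. There the conditional mean of $X$ given the environment
has exponential growth rate $\nu-1/24$ \cite{ACQ}, so the critical value, in the usual
sense for branching in random environment, is $\nu=1/24$. For lattice models the
sign of this rate decides survival \cite{CY}, and Garet and Marchand \cite{GM} proved
extinction in the critical case, without a rate.

Two classical rates are available for comparison. Without an environment, a critical
population survives until time $t$ with probability of order $1/t$, by Kolmogorov's
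estimate. In an environment that is constant in space, the order is $t^{-1/2}$
\cite{Ko,BH}. The expected lifetime is infinite in both cases. Our second theorem shows
that white noise moves the exponent to the other side of Kolmogorov's.

By a solution of \eqref{SPDE} we mean a nonnegative weak solution that is continuous in
time for each of the norms $\sup_xe^{c|x|}|X(x)|$, $c>0$. Such solutions exist by
\cite{Sh}. The state $0$ is absorbing, and we let $\zeta$ be its hitting time.

\begin{thm}\label{thm2}
Let $X$ solve \eqref{SPDE} with $\nu=1/24$ and $X_0=r\mu$, where $r>0$ and
$0\le\mu\in C_c(\RR)$.
\begin{itemize}
\item[{\bf(a)}] There is an absolute constant $\kappa>0$ such that
$\PP(\zeta>t)\le C(X_0)\,t^{-1-\kappa}$ for all $t>0$.
\item[{\bf(b)}] $\EE\zeta\le(2+o(1))(\log r)^3$ as $r\to\infty$.
\end{itemize}
\end{thm}

\begin{rem}\rm
The dual of \eqref{SPDE} is $\partial_tv=\frac12v''+\nu v-v^2+v\dot W$, and $\log v$ is a
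KPZ interface below a soft wall. This is the multiplicative noise model of \cite{GMT},
also used for nonequilibrium wetting \cite{Ba}. The survival probability corresponds to
its order parameter, which decays like $t^{-1.18}$ in simulations \cite{Ki}.
Part (a) proves that the decay is faster than $1/t$ by a power. We do not identify the
exponent, and we prove no lower bounds here.
\end{rem}

\begin{rem}\rm
In the language of \cite{MXZ}, $\zeta$ is the greatest height reached by the lifetime
process before its local time at zero exceeds the initial mass. Our proofs do not use
a snake. Constructing one for the planar process $\cX$ is an open problem.
\end{rem}

\subsection{Structure of the paper}
Both proofs exploit the fact that, for white noise, the two variances in \eqref{MP2}
add up to $(1+X)^2-1$. In the dual equation this means that the nonlinear term is
produced by the exponential martingale of the total mass. Section \ref{sec2} makes this
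precise in the plane. The use of a change of measure to create an interaction goes
back to Dawson \cite{Da}; what matters here is that the density is bounded and
depends only on the flow. Section \ref{sec3} proves Theorem \ref{thm1}.

Section \ref{sec4} constructs explicit Lyapunov functions for \eqref{SPDE}, and
Section \ref{sec5} deduces Theorem \ref{thm2}. These two sections are independent of the
previous ones. They use the classical Lax pair of the Kadomtsev--Petviashvili equation,
whose connection with KPZ distribution functions was found by Quastel and Remenik
\cite{QR}. They also use Brownian motion in an exponential potential \cite{MY}, which
appears in the stationary measure of the KPZ equation on an interval \cite{BLD}.

\medskip\noindent{\bf Notation.} The positive constants $c,C$ may change between
occurrences. In Sections \ref{sec2} and \ref{sec3} they may depend on $\mu$, the test
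functions and the time horizon, but not on $\ep$, which is always small.

\section{The dual equation and useful bounds}\label{sec2}
Here and in Section \ref{sec3} we write $\beta,g,W$ for $\beta_\ep,g_\ep,W^\ep$, and put
$\cX^\ep=\beta X^\ep$. Let $Z_tf$ be the solution of \eqref{SHE} started from $f\ge0$,
and $V_tf$ that of
\begin{equation}\label{dual}
\partial_tv=\tfrac12\Delta v-\beta v^2+v\dot W .
\end{equation}
The log-Laplace formula of \cite{MX} (see also \cite{CRZ}), after rescaling the mass,
states that
\begin{equation}\label{duality}
\EE\exp(-\cX^\ep_t(f))=\EE\exp(-\cX^\ep_0(V_tf)).
\end{equation}
By the comparison principle, $f\mapsto V_tf$ is concave, and
\begin{equation}\label{comp}
0\le V_tf-V_tf'\le Z_t(f-f')\qquad\text{for }f\ge f'\ge0 .
\end{equation}

Let $k_t(x)=\EE[Z_t1(0)\,Z_t1(x)]$. Then $k_t=T_t1$, where $T_t$ is the semigroup generated
by $\Delta+g$. In particular $k_t$ increases with $t$, and $k_t\le k_t(0)$ by the
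Cauchy--Schwarz inequality.

\begin{lemma}\label{lem:second}
For $t\le T$ we have $\int gk_t\le\beta k_t(0)\le C$. Consequently, for $f\ge0$,
\[
\beta\,\EE(Z_tf(x))^2\le C\|f\|_\infty^2,\qquad
\beta\,\EE\|Z_tf\|_2^2\le C\|f\|_\infty\|f\|_1 .
\]
\end{lemma}
\paragraph{Proof:}
We have $k_t=1+\int_0^tP_{2(t-s)}(gk_s)\,ds$. For a fixed nonzero $0\le\phi\in C_c$,
keeping only $s\in[T,T+1]$ gives
\[
\Var Z^\ep_{0,T+1}(1,\phi)=\iint\phi(x)\phi(y)\big(k_{T+1}(x-y)-1\big)dx\,dy\ge c\int gk_T .
\]
So $\int gk_T\le C$ by (S2). For $x$ in the support of $J_\ep$, the same integral equation
gives
\[
k_T(0)-k_T(x)\le\beta k_T(0)\int J_\ep(y)\int_0^\infty|p_{2s}(y)-p_{2s}(y-x)|\,ds\,dy
\le C\beta k_T(0),
\]
since the inner integral equals $(2\pi)^{-1}\big|\log(|y|/|y-x|)\big|$. Hence
$\int gk_T\ge\frac12\beta k_T(0)$, which proves the first assertion. The others follow from
$Z_tf\le\|f\|_\infty Z_t1$ and from the identity
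$\int\EE[Z_tf(x)Z_t1(x)]dx=k_t(0)\|f\|_1$, which holds by translation invariance.
\qed

\begin{lemma}\label{lem:energy}
For $t\le T$, $\EE\cX^\ep_t(1)^2\le C$. For fixed $t>0$ and all $\delta\le1$,
\[
\EE\|\cX^\ep_t-P_\delta\cX^\ep_t\|_{H^{-1}}^2\le C\delta .
\]
\end{lemma}
\paragraph{Proof:}
The second moment equation that follows from the martingale problem gives
\[
\EE\iint g(x-y)\cX^\ep_t(dx)\cX^\ep_t(dy)
=\iint T_tg(x-y)\mu(dx)\mu(dy)+2\beta\mu(1)\int_0^tT_sg(0)\,ds .
\]
Since $\int T_tg=\int gk_t$ and $\int_0^tT_sg\,ds=k_t-1$, this is bounded by
Lemma \ref{lem:second}. As $g\ge0$, the expected quadratic variation associated with any
test function bounded by $1$ therefore grows at a bounded rate. Taking the test
function $1$ gives the first claim. Taking $e^{i\xi\cdot x}$ gives
\[
\EE|\widehat{\cX^\ep_t}(\xi)|^2\le\mu(1)^2e^{-t|\xi|^2}+C\int_0^te^{-s|\xi|^2}ds
\le\frac C{1+|\xi|^2}.
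\]
Multiply by $(1-e^{-\delta|\xi|^2/2})^2(1+|\xi|^2)^{-1}$ and integrate over $\RR^2$.
\qed

We come to the main estimate of this section. Fix $t_i$ and $f_i$ as in \eqref{defM}.
Let $v$ and $u$ solve \eqref{dual} and \eqref{SHE} on $[0,T]$, starting from $0$, with
$f_i$ added to the solution at time $T-t_i$. By \eqref{duality} and the Markov property,
\begin{equation}\label{multi}
\EE\exp\Big(-\sum_i\cX^\ep_{t_i}(f_i)\Big)=\EE e^{-\mu(v_T)} .
\end{equation}
Define the continuous martingale
\[
M^\ep_r=\int u_r-\sum_{i:\,t_i\ge T-r}\int f_i=\int_0^r\!\!\int u_s(x)\,W(ds,x)\,dx .
\]

\begin{prop}\label{prop:gir}
For every Lipschitz function $F$ on $\RR_+$,
\[
\Big|\EE F(\mu(v_T))
-\EE\big[F(\mu(u_T))\,e^{-M^\ep_T-\frac12\langle M^\ep\rangle_T}\big]\Big|\le C_F\sqrt\beta .
\]
\end{prop}
\paragraph{Proof:}
Since $M^\ep\ge-\sum_i\int f_i$, the exponential local martingale of $-M^\ep$ is bounded.
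Let $\QQ$ be the probability measure that it defines. By Girsanov's theorem,
$\widetilde W_r=W_r+\int_0^rg*u_s\,ds$ has under $\QQ$ the original law of $W$. Between the
times $T-t_i$,
\[
du=\big(\tfrac12\Delta u-u\,(g*u)\big)dr+u\,d\widetilde W .
\]
The extra drift is negative, so $u$ is at most the solution of the linear equation driven
by $\widetilde W$. Lemma \ref{lem:second} gives $\EE_\QQ\|u_r\|_2^2\le C/\beta$.

The noise and the data are smooth in space, so It\^o's formula applies to $\|u_r\|_2^2$.
Under $\QQ$ its drift is
\[
-\|\nabla u\|_2^2+g(0)\|u\|_2^2-2\int u^2\,(g*u).
\]
Discard the last term and recall that $g(0)=\beta\ep^{-2}J(0)$. Integrating over each of
the finitely many time intervals gives $\int_0^T\EE_\QQ\|\nabla u_r\|_2^2\,dr\le C\ep^{-2}$.
Since $\|J_\ep*u-u\|_2\le C\ep\|\nabla u\|_2$, we obtain
\begin{equation}\label{osc}
\int_0^T\EE_\QQ\|J_\ep*u_r-u_r\|_2^2\,dr\le C .
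\end{equation}

Now realize $v$ under $\QQ$ with the driving noise $\widetilde W$. The difference $D=v-u$
starts at zero, has no jumps, and satisfies
\[
dD=\big(\tfrac12\Delta D-\beta(u+v)D+\beta u\,(J_\ep*u-u)\big)dr+D\,d\widetilde W .
\]
Apply It\^o's formula to $\int(\sqrt{D^2+\eta^2}-\eta)\,dx$. The first two drift terms
contribute nonpositive amounts. The It\^o correction is at most
$g(0)\int(|D|\wedge\eta)\,dx$, which vanishes as $\eta\downarrow0$. Hence, by \eqref{osc}
and the Cauchy--Schwarz inequality,
\[
\EE_\QQ\|v_T-u_T\|_1\le\beta\int_0^T\EE_\QQ\big[\|u_r\|_2\,\|J_\ep*u_r-u_r\|_2\big]dr
\le C\sqrt\beta .
\]
This suffices because $\mu$ has a bounded density.
\qed

\section{Proof of Theorem \ref{thm1}}\label{sec3}
\subsection{Finite dimensional distributions}
We first note that (S1) extends to the test function $1$. For $\phi\ge0$, the processes
\[
r\mapsto Z^\ep_{t-r,t}(P_{t-r}\phi,f),\qquad
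t\mapsto Z^\ep_{0,t}(f,P_{T-t}\phi),\qquad t\mapsto\cX^\ep_t(P_{T-t}\phi)
\]
are nonnegative martingales, whenever integrable, and their means do not depend on $\ep$.
For large $R$ and $s\le T$ we have
${\bf1}_{|\cdot|>R}\le2P_s{\bf1}_{|\cdot|>R/2}$. Doob's inequality therefore shows that
the mass outside a large ball is small in probability, uniformly in $\ep$ and in time.

After reversing time, it follows that $(\mu(u_T),M^\ep)$ converges in law in
$\RR\times C[0,T]$ to $(A,M)$, where $A=\sum_i\cZ_{0,t_i}(\mu,f_i)$. By (S2), $M$ is a
continuous martingale bounded in $L^4$. In the same way, for $\phi\in\{\mu,1\}$ and
$0\le f\in C_c^\infty$,
\begin{equation}\label{forward}
t\mapsto\cZ_{0,t}(\phi,P_{T-t}f)\quad\text{is a continuous martingale bounded in }L^4 .
\end{equation}

When continuous local martingales converge in law, they do so jointly with their
quadratic variations \cite[Section VI.6]{JS}. The limiting bracket is a function of $M$,
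so the convergence is also joint with that of $\mu(u_T)$. Apply
Proposition \ref{prop:gir} with $F(x)=e^{-x}$. The integrand there is uniformly bounded,
so \eqref{multi} converges to the right side of \eqref{formula}. Each $\cX^\ep_t$ has mean
$P_t\mu$ and is therefore tight in $\cM_F$. We conclude that the finite dimensional
distributions of $\cX^\ep$ converge to those of a process $\cX$ that satisfies
\eqref{formula}.

\subsection{Tightness}
\begin{lemma}\label{lem:cont}
For $0\le f\in C_c^\infty$, the process $N_t=\cX_t(P_{T-t}f)$, $t\le T$, is a martingale
with a continuous version.
\end{lemma}
\paragraph{Proof:}
The martingale property passes to the limit by Lemma \ref{lem:energy}. By monotone
approximation and \eqref{forward}, formula \eqref{formula} remains true for
$f_i=c_iP_{T-t_i}f$ with $c_i\ge0$. Put $S=A+M_T$, which is bounded below, and
$Q=\langle M\rangle_T$. Then
\[
\EE\exp\Big(-\la\sum_ic_iN_{t_i}\Big)=\EE e^{-\la S-\la^2Q/2},\qquad\la\ge0 .
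\]
Since $S\in L^4$ and $Q\in L^2$, we may differentiate four times at $0$:
\[
\EE\Big(\sum_ic_iN_{t_i}\Big)^4=\EE\big[S^4-6S^2Q+3Q^2\big].
\]
Both sides are polynomials in $(c_i)$, so the identity holds for real $c_i$. By the
Burkholder--Davis--Gundy inequality, the right side is at most $C(\EE A^4+\EE M_T^4)$.

For the combination $N_t-N_s$, the variables $A$ and $M_T$ are the increments over $[s,t]$
of the two martingales in \eqref{forward}. For a continuous martingale bounded in $L^4$,
the sum of the fourth moments of the increments along a partition tends to zero with
the mesh. The same therefore holds for $N$. In particular $N$ is continuous in
probability and has a c\`adl\`ag version. By Fatou's lemma this version has no jumps.
\qed

We use a theorem of Aldous \cite[Proposition 1.2]{Al}: martingales that are uniformly
integrable at each time, and whose finite dimensional distributions converge to those
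of a continuous process, converge in the Skorohod topology. By Lemmas \ref{lem:energy}
and \ref{lem:cont}, it applies to $\cX^\ep_t(P_{T-t}f)$ for every $T$.

For $0\le T-t\le\delta$, this martingale differs from $\cX^\ep_t(f)$ by at most
$C\delta\,\cX^\ep_t(1)$, and the supremum of the total mass is tight. Covering a time
interval by pieces of length $\delta$ shows that $\cX^\ep_\cdot(f)$ is tight in
$C[0,\infty)$. We have already bounded the mass outside large balls. The usual criterion
\cite[Theorem II.4.1]{Pe} now gives tightness in $C_{\cM_F}[0,\infty)$ and proves (a).

\subsection{The Markov property}
Fix $t>0$ and $0\le f\in C_c^\infty$. Let $L^\ep(\rho)=\EE e^{-\rho(V_tf)}$ for
$\rho\in\cM_F$. On densities, the functions $L^\ep$ are uniformly Lipschitz for the $L^1$
norm, and they converge on $C_c$ by (a). They therefore converge to a continuous
function $L$, uniformly on compact sets of densities.

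Let $\sigma=\rho-P_\delta\rho$. The mild form of \eqref{dual} and the bound
$\beta\,\EE(V_sf(x))^2\le C$ give
\[
\EE|\sigma(V_tf)|\le|\sigma(P_tf)|+C\int_0^t\|P_s\sigma\|_1\,ds
+C\Big(\int_0^t\|P_s\sigma\|_2^2\,ds\Big)^{1/2}.
\]
Since $\|P_s\sigma\|_1\le C\rho(1)\sqrt{\delta/s}$, this yields
\[
|L^\ep(\rho)-L^\ep(P_\delta\rho)|\le C\sqrt\delta\,\rho(1)+C\|\rho-P_\delta\rho\|_{H^{-1}} .
\]
For $\rho=\cX^\ep_s$ with $s>0$, the right side has expectation at most $C\sqrt\delta$,
by Lemma \ref{lem:energy}. The map $P_\delta$ is continuous from $\cM_F$ to $L^1$. We may
thus pass to the limit in the Markov property of $\cX^\ep$, tested against bounded
continuous functions of the past, and obtain
\[
\EE\Big|\EE\big[e^{-\cX_{s+t}(f)}\,\big|\,\cX_r,\ r\le s\big]-L(P_\delta\cX_s)\Big|
\le C\sqrt\delta .
\]
The conditional expectation is therefore almost surely $\lim_nL(P_{2^{-n}}\cX_s)$. This also
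holds for $s=0$. As $L$ does not depend on $s$, (b) follows.

\subsection{Extinction}
For a constant $\la>0$, let $m^\ep(t,\la)=\EE V_t\la(x)$, which does not depend on $x$. It is
decreasing in $t$, and increasing and concave in $\la$. By concavity of $V$ and independence
of the noise over disjoint time intervals,
\begin{equation}\label{semi}
m^\ep(t+s,\la)\le m^\ep\big(s,m^\ep(t,\la)\big).
\end{equation}

\begin{lemma}\label{lem:m}
For all $t,\la>0$, $\limsup_{\ep\to0}m^\ep(t,\la)\le C_\vartheta\,t^{-1}\log(2+1/t)$.
\end{lemma}
\paragraph{Proof:}
Fix $\phi\in C_c^\infty$ with $0\le\phi\le1$ and $\int\phi=1$. Suppose first that $t\le1$ and
$\la t\le1$. Put $f=\phi^t$, let $\rho=f/t$, which is a probability density, and set
\[
A=\cZ_{0,t}(\rho,f),\qquad Y=\cZ_{0,t}(1,f)-t .
\]
Then $Y\ge-t$ and $A\le(Y+t)/t$. By \eqref{comp},
\[
m^\ep(t,\la)\le\EE\rho(V_t(\la f))+\la(1-\EE A).
\]
Apply Proposition \ref{prop:gir} with $F(x)=x$, discard the bracket, and let $\ep\to0$. Using
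$e^{-y}\le1-y+y^2$ for $y\ge-1$, we get
\[
\limsup_{\ep\to0}m^\ep(t,\la)\le\la\,\EE[Ae^{-\la Y}]+\la(1-\EE A)
\le\la-\la^2\,\EE[AY]+\la^3\,\EE[AY^2].
\]
By scaling and (S2), $\EE\cZ_{0,t}(1,f)^3\le Ct^3$, so $\EE[AY^2]\le Ct^2$. The covariance
density in (S3) is nonnegative, and so
\[
\EE[AY]\ge t\,\Var\cZ^{\vartheta+\log t}_{0,1}(\phi,\phi)
\ge ct\int_0^{1/4}G_{\vartheta+\log t}(s)\,ds\ge\frac{ct}{\log(2/t)} .
\]
Choose $t=t(\la)=\eta(1+\la)^{-2}$, with $\eta$ a small constant. For each $\la$ and all
sufficiently small $\ep$, we then have
\[
m^\ep(t(\la),\la)\le\la':=\la-\frac{c\,\la^2\,t(\la)}{\log(2+\la)},\qquad\la'\ge\la/2 .
\]
Note that $t(\la)\le C\int_{\la'}^\la y^{-2}\log(2+y)\,dy$. Iterate by means of \eqref{semi}.
Starting from any $\la$, the bound falls below a given level $\ell$ after finitely many
steps, of total duration at most
\[
C\int_{\ell/2}^\infty y^{-2}\log(2+y)\,dy\le C\ell^{-1}\log(2+\ell).
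\]
Inverting this relation proves the lemma.
\qed

By \eqref{duality}, $\EE[1-e^{-\la\cX^\ep_t(1)}]\le\cX^\ep_0(1)\,m^\ep(t,\la)$. Letting
$\ep\to0$ and then $\la\to\infty$ gives (c). For (d), take
$\la_\ep=1/\cX^\ep_0(1)\to\infty$. By concavity, for every fixed $\la$ and small $\ep$,
\[
\EE\big[1-e^{-X^\ep_t(1)/X^\ep_0(1)}\big]\le\frac{m^\ep(t,\la_\ep)}{\la_\ep}
\le\frac{m^\ep(t,\la)}{\la}.
\]
The same two limits finish the proof of Theorem \ref{thm1}.
\qed

\section{Lyapunov functions on the line}\label{sec4}
From now on $d=1$ and $\nu=1/24$. To a $\sigma$-finite measure $\pi$ on continuous paths
$h:\RR\to\RR$ we associate the functional
\[
\Phi_\pi(X)=\pi\big[1-e^{-X(e^h)}\big].
\]
If the noise coefficient in \eqref{SPDE} is $\sqrt{2\gamma X+X^2}$, the generator acts on this
functional, at smooth $X$, by
\begin{equation}\label{gen}
\cG_\gamma\Phi_\pi(X)=\int\pi\Big[e^{-X(e^h)}
\Big\{\big(\tfrac12X''+\tfrac1{24}X\big)(x)\,e^{h(x)}
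-\big(\gamma X+\tfrac12X^2\big)(x)\,e^{2h(x)}\Big\}\Big]dx .
\end{equation}

We denote the value of $h$ by $z$, and write $\partial=\partial_z$. Let $\psi_\pm(x,z)$ be
positive solutions of
\[
\partial_x\psi_\pm=\mp(\tfrac12\partial^2-\gamma e^z)\psi_\pm .
\]
Define $\pi$ on $[-L,L]$ as Wiener measure, with Lebesgue initial distribution, weighted by
\[
\psi_-(-L,h(-L))\,\exp\Big(-\gamma\int_{-L}^Le^{h}\Big)\,\psi_+(L,h(L)).
\]
We use two choices, for both of which these measures are consistent in $L$.

\begin{itemize}
\item[(I)] $\gamma=1$ and $\psi_\pm=\psi(z):=K_0(\sqrt8\,e^{z/2})$, where $K_0$ is the modified
Bessel function. Thus $\psi''=2e^z\psi$, $\psi'<0$ and $\psi'(-\infty)=-1/2$, and $\psi$
decays faster than any exponential at $+\infty$. The measure $\pi$ is stationary, with
marginal $\psi^2dz$. Given $h(x)$, the two halves of the path are independent diffusions
with the negative drift $\psi'/\psi$. We write $\Phi$ for $\Phi_\pi$.
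\item[(II)] $\gamma=0$, $\psi_-=e^{-az+a^2x/2}$ and $\psi_+=e^{-bz-b^2x/2}$, where
$|a|,|b|\le1$ and $k=a+b\in(0,1)$. We write $\Psi$ for $\Phi_\pi$. Integrating out $h(0)$
gives
\begin{equation}\label{Psi}
\Psi(X)=\frac{\Gamma(1-k)}k\,\EE\big[X(\omega e^B)^k\big],
\end{equation}
where $B$ is a two-sided Brownian motion with $B(0)=0$, and $\omega(x)$ equals $e^{-bx}$ for
$x\ge0$ and $e^{ax}$ for $x<0$.
\end{itemize}

In case (I), define
\[
\chi(z)=\frac{e^z}{12}\Big(1-2\frac{\psi'(z)}{\psi(z)}\Big)>0,\qquad
G_X(x)=\pi\big[\chi(h(x))(1-e^{-X(e^h)})\big].
\]
From $(\psi'^2-2e^z\psi^2)'=-2e^z\psi^2$ we get $\int e^z\psi^2dz=1/8$. An integration by
parts then gives
\begin{equation}\label{mass}
\pi[\chi(h(x))]=\frac16\int e^z\psi^2dz=\frac1{48}.
\end{equation}

\begin{prop}\label{prop:lyap}
For nonzero $0\le X\in C_c^\infty(\RR)$,
\[
\cG_1\Phi(X)\le-2\sup_xG_X(x),\qquad\cG_0\Psi(X)=\frac{a^3+b^3}6\,\Psi(X).
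\]
\end{prop}
The second identity is a fractional analogue of Kardar's bound states \cite{Ka}. By
\eqref{mass}, the first says that $\Phi$ decreases at rate at least $1/24-o(1)$ as soon as the
population is large somewhere, whatever its shape.

\paragraph{Proof:}
{\it Step 1: a conservation law.} Suppose that $X$ is supported in $(-L,L)$. Put $w=\gamma+X$ and
\begin{align*}
H&=\tfrac12\partial^2-w(x)e^z,\\
\Lambda&=\partial^3-3w(x)e^z\partial-\tfrac32w(x)e^z+3w'(x)e^z,\\
R&=\big(\tfrac12w''(x)+\tfrac1{24}w(x)\big)e^z-\tfrac12w(x)^2e^{2z}.
\end{align*}
A subscript $0$ will denote the same objects for $X=0$. For any smooth function $U(z)$,
\[
\big[\tfrac12\partial^2-U,\ \partial^3-3U\partial-\tfrac32U'\big]=\tfrac14U'''-3UU' .
\]
Also $[H,3w'e^z]=3w'e^z\partial+\frac32w'e^z$, which cancels all of $\partial_x\Lambda$ except
$3w''e^z$. Taking $U=we^z$, we obtain
\begin{equation}\label{lax}
\partial_x\Lambda+[H,\Lambda]=6R .
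\end{equation}

For a two-sided Brownian motion $B$ with $B(x)=0$, let
\[
F_+(x,z)=\EE\Big[\exp\Big(-e^z\int_x^Lwe^B\Big)\psi_+(L,z+B(L))\Big],
\]
and define $F_-$ in the same way, with $[-L,x]$ and $\psi_-(-L,\cdot)$. These functions are
smooth, $\partial_xF_\pm=\mp HF_\pm$, and
\[
\pi\big[e^{-X(e^h)};\,h(x)\in dz\big]=F_-F_+\,dz .
\]
By \eqref{lax},
\begin{equation}\label{cons}
\partial_x(F_-\Lambda F_+)
=\tfrac12\partial\big(\partial F_-\cdot\Lambda F_+-F_-\,\partial\Lambda F_+\big)+6R\,F_-F_+ .
\end{equation}

We subtract the same identity for $X=0$ and integrate over $[-L,L]\times\RR$. The boundary
terms in $z$ vanish, for the following reasons. For $I\ge0$ and $i\ge1$,
\[
|\partial^ie^{-e^zI}|\le C_i\min\big(e^zI,\,e^{-e^zI/2}\big).
\]
As $z\to-\infty$, each product $\partial^iF_-\,\partial^jF_+$ therefore differs from
$\partial^i\psi_-\,\partial^j\psi_+$ by $O(z^2e^{(1-k)z})$, where $k=0$ in case (I). As
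$z\to+\infty$, the products $\partial^iF_-\,\partial^jF_+$ decay faster than any exponential.
In case (I) this comes from $\psi$, and in case (II) from the finiteness of all negative
moments of $X(e^B)$. The subtracted terms also decay at $+\infty$; in case (II) they are
$O(e^{-kz})$. All these bounds are uniform in $x\in[-L,L]$.

We have $F_+=\psi_+$ at $x=L$ and $F_-=\psi_-$ at $x=-L$. At both endpoints
$\Lambda=\Lambda_0$, and this operator is skew-symmetric. Finally, \eqref{gen} equals
$\iint(R-R_0)F_-F_+$. The result of the integration is thus
\begin{align}\label{master}
\cG_\gamma\Phi_\pi(X)={}&\int_{-L}^L\!\int R_0\,(\psi_-\psi_+-F_-F_+)\,dz\,dx\\
&-\frac16\int(\psi_--F_-)\Lambda_0\psi_+\,dz\Big|_{x=L}
-\frac16\int(\psi_+-F_+)\Lambda_0\psi_-\,dz\Big|_{x=-L}.\nonumber
\end{align}
In case (II), $R_0=0$, $\Lambda_0\psi_+=-b^3\psi_+$ and $\Lambda_0\psi_-=-a^3\psi_-$. This proves
the claim for $\Psi$.

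\medskip\noindent{\it Step 2: the sign in case {\rm(I)}.} Here $\Lambda_0\psi=6\chi\psi$, so the
second line of \eqref{master} is $-G_X(L)-G_X(-L)$. Applying \eqref{lax} with $X=0$ to $\psi$
gives
\[
\tfrac12(\psi^2\chi')'=R_0\psi^2=\big(\tfrac1{24}e^z-\tfrac12e^{2z}\big)\psi^2 .
\]
The right side is first positive and then negative, and $\psi^2\chi'$ vanishes at $\pm\infty$.
Hence $\chi'>0$.

Write $F_\pm=\psi u_\pm$. Then $u_+(x,z)$ is the conditional expectation of
$\exp(-\int_x^\infty Xe^h)$ given $h(x)=z$, and similarly for $u_-$. By the comparison theorem
for one-dimensional diffusions, $\partial u_\pm\le0$. Integration by parts gives
\[
\int R_0\psi^2(1-u_-u_+)\,dz
=-\frac12\int\psi^2\chi'\,\big(|\partial u_-|\,u_++u_-|\partial u_+|\big)\,dz .
\]
On the other hand, $G_X(x)=\int\chi\,(\psi^2-F_-F_+)\,dz$. When we differentiate in $x$ the
potential terms cancel, and
\[
G_X'(x)=\frac12\int\psi^2\chi'\,(u_+\partial u_--u_-\partial u_+)\,dz .
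\]
So the inner integral in the first line of \eqref{master} is at most $-|G_X'(x)|$. Therefore
\[
-\cG_1\Phi(X)\ge G_X(-L)+\int_{-L}^L|G_X'|\,dx+G_X(L)\ge2\sup_{[-L,L]}G_X .
\]
Since $L$ can be arbitrarily large, the proposition follows.
\qed

\section{Proof of Theorem \ref{thm2}}\label{sec5}
Let $(\cF_t)$ be the filtration of the solution. For $q\ge1$, the process $qX$ has generator
$\cG_q$. With $\pi$ as in case (I), set
\[
D_q(Y)=2\sup_xG_Y(x)+(q-1)\int Y(x)\,\pi\big[e^{2h(x)}e^{-Y(e^h)}\big]dx .
\]
Proposition \ref{prop:lyap} and \eqref{gen} give, at smooth compactly supported functions,
\begin{equation}\label{drifts}
\cG_q\Phi\le-D_q,\qquad\cG_1\Psi\le\tfrac16(a^3+b^3)\Psi .
\end{equation}

\begin{lemma}\label{lem:ito}
The processes
\[
\Phi(qX_t)+\int_0^tD_q(qX_s)\,ds\qquad\text{and}\qquad e^{-(a^3+b^3)t/6}\,\Psi(X_t)
\]
are supermartingales.
\end{lemma}
\paragraph{Proof:}
Put $Y=qX$, with $q=1$ in case (II). Stop when $\sup_xe^{10|x|}Y_t(x)\ge K$ or $Y_t(1)\le1/K$.
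Let a superscript $\delta$ denote convolution with a smooth even probability density supported
in $[-\delta,\delta]$, where $\delta\le1$.

Before the stopping time, $Y^\delta$ has mass at least $1/(2K)$ in a fixed compact interval.
Consequently,
\begin{equation}\label{dom}
\pi\big[e^{ih(x)}e^{-Y^\delta(e^h)}\big]\le C_Ke^{6|x|},\qquad i=1,2 .
\end{equation}
In case (I) this is immediate from stationarity. In case (II), integrate out $h(0)$ and use the
Cauchy--Schwarz inequality. By \eqref{dom} and a smooth cutoff, the inequalities
\eqref{drifts} hold at $Y^\delta_t$.

For fixed $h$, apply It\^o's formula to $1-\exp(-Y_t((e^h)^\delta))$. Then integrate with
respect to $\pi$, as \eqref{dom} permits. We find that $\Phi_\pi(Y_t^\delta)$ has drift
$\cG_q\Phi_\pi(Y_t^\delta)$ plus the error
\[
\int\pi\Big[e^{-Y^\delta(e^h)}\Big\{\big(qY^\delta+\tfrac12(Y^\delta)^2\big)e^{2h}
-\big(qY+\tfrac12Y^2\big)\big((e^h)^\delta\big)^2\Big\}(x)\Big]dx .
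\]
The error contains no derivatives. It tends to zero boundedly as $\delta\downarrow0$, by
continuity of $Y$ and $h$ and the domination used for \eqref{dom}. Apply \eqref{drifts}, let
$\delta\downarrow0$ and then $K\to\infty$, and use Fatou's lemma. The stopping times increase to
$\zeta$, after which both processes are constant.
\qed

\begin{prop}\label{prop:life}
For every $\eta\in(0,1)$ there is $q\ge1$ such that, for all $t\ge0$,
\[
\EE\big[(\zeta-t)^+\,\big|\,\cF_t\big]\le\frac{24}{1-\eta}\,\Phi(qX_t)+2\cdot{\bf1}_{\zeta>t}.
\]
\end{prop}
\paragraph{Proof:}
We first show that, for large $q$,
\begin{equation}\label{Dlow}
D_q(Y)\ge(1-\eta)/24\qquad\text{whenever }Y(1)\ge1 .
\end{equation}
This is clear if $\sup G_Y\ge(1-\eta)/48$. Otherwise, by \eqref{mass},
$\pi[\chi(h(x))e^{-Y(e^h)}]\ge\eta/48$ for every $x$. The finite measure $\chi\psi^2dz$ is
absolutely continuous with respect to $e^{2z}\psi^2dz$. Hence
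$\pi[e^{2h(x)}e^{-Y(e^h)}]\ge c(\eta)>0$ for every $x$, and $D_q(Y)\ge(q-1)c(\eta)$. This proves
\eqref{Dlow}.

By Lemma \ref{lem:ito}, the conditional expectation of the time spent after $t$ with
$X_s(1)\ge1$ is at most $24\,\Phi(qX_t)/(1-\eta)$.

For the remaining time, note that $X_s(1)$ has drift $X_s(1)/24$, and that its quadratic
variation grows at rate at least $2X_s(1)$. Let $\phi(y)=y(1-\log y)$ on $[0,1]$, and $\phi=1$ on
$[1,\infty)$. Before time $\zeta$, the drift of $\phi(X_s(1))$ is zero when $X_s(1)>1$. When
$X_s(1)=y<1$, it is at most $\frac1{24}y\log(1/y)-1\le-\frac12$. So the expected time spent with
$0<X_s(1)<1$ is at most $2$.
\qed

\paragraph{Proof of Theorem \ref{thm2}(b):}
In case (I) the drift of $h$ is negative. Given $h(0)$, we can therefore couple $h$ with a
two-sided Brownian motion so that
\begin{equation}\label{couple}
h(x)\le h(0)+B(x),\qquad x\in\RR .
\end{equation}
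Jensen's inequality and $\psi(z)\sim|z|/2$ at $-\infty$ now give
\[
\Phi(qr\mu)\le\int\min(1,Cqre^z)\,\psi(z)^2dz=\Big(\frac1{12}+o(1)\Big)(\log r)^3 .
\]
Apply Proposition \ref{prop:life} at $t=0$. Let $r\to\infty$ and then $\eta\downarrow0$.
\qed

To gain a power of $t$, we compare $\Phi(X_t)$ with $t$ on the event of survival. For $n\ge1$ put
\[
N_n(X)=X\big(e^{|\cdot|/n}\big)^{1/n}.
\]

\begin{lemma}\label{lem:N}
There is an absolute constant $C$ such that $\Phi(X)\le Cn^3N_n(X)$ for $n\ge1$, and
\[
\EE\big[N_n(X_{s+t})\,\big|\,\cF_s\big]\le CN_{n/2}(X_s)^{1/2}
\qquad\text{for }n\ge2,\ 0\le t\le n^3 .
\]
\end{lemma}
\paragraph{Proof:}
Let $\Xi=\sup_x(B(x)-|x|/n)$. This is the maximum of two exponential variables of rate $2/n$, so
$\EE e^{\Xi/n}\le4$. By \eqref{couple} and the inequality $1-e^{-y}\le y^{1/n}$,
\[
\Phi(X)\le4N_n(X)\int e^{z/n}\psi(z)^2dz\le Cn^3N_n(X).
\]
Next take $a=2/n$ and $b=-1/n$ in case (II), so that $k=1/n$. Then
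\[
X(\omega)^{1/n}\le\EE\big[X(\omega e^B)^{1/n}\big]\le4N_{n/2}(X)^{1/2}.
\]
The lower bound follows from $\EE\log X(\omega e^B)\ge\log X(\omega)$ and Jensen's inequality.
The upper bound follows from $\omega e^B\le e^{\Xi}e^{2|\cdot|/n}$. By \eqref{Psi} and
Lemma \ref{lem:ito},
\[
\EE\big[X_{s+t}(\omega)^{1/n}\,\big|\,\cF_s\big]\le4e^{7/6}N_{n/2}(X_s)^{1/2}.
\]
Since $\omega(x)=e^{|x|/n}$ for $x\ge0$, it remains to add the mirror image of this estimate.
\qed

\paragraph{Proof of Theorem \ref{thm2}(a):}
For $j\ge0$ let $t_j=8^j$ and
\[
\alpha_j=t_j\,\PP(\zeta>t_j),\qquad y_j=t_j\,\EE N_{2^j}(X_{t_j}),\qquad S_j=\sum_{i\ge j}\alpha_i .
\]
The first moment formula shows that $y_0<\infty$. Since $N_n(0)=0$, Lemma \ref{lem:N} and the
Cauchy--Schwarz inequality give
\begin{equation}\label{rec1}
y_{j+1}\le C\sqrt{y_j\alpha_j}\le\tfrac12y_j+C_1\alpha_j .
\end{equation}
Use Proposition \ref{prop:life} with $\eta=1/2$, together with $\Phi(qX)\le q\Phi(X)$ and
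Lemma \ref{lem:N}. This gives
\begin{equation}\label{rec2}
\tfrac78S_{j+1}\le\EE(\zeta-t_j)^+\le C_2(y_j+\alpha_j).
\end{equation}
The constants $C_1$ and $C_2$ are absolute. Put $E_j=S_j+y_j/(2C_1)$, which is finite. By
\eqref{rec1} and then \eqref{rec2},
\[
E_{j+1}\le E_j-\frac{\alpha_j}2-\frac{y_j}{4C_1}\le(1-c)E_j
\]
for an absolute $c\in(0,1)$. Hence $\PP(\zeta>8^j)\le E_0\,8^{-j}(1-c)^j$. By monotonicity in
$t$, the claim follows with $8^{-\kappa}=1-c$.
\qed

\end{document}
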